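\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{thm}{Theorem}[section]
\newtheorem{la}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Remark}[thm]{Remark}
\newtheorem{Number}[thm]{\!\!}
\newenvironment{rem}{\begin{Remark}\rm}{\end{Remark}}
\newenvironment{numba}{\begin{Number}\rm}{\end{Number}}
\newcommand{\Punkt}{\nopagebreak\hspace*{\fill}$\Box$\medskip\par}
\newenvironment{proof}{{\noindent\bf Proof.}}{\Punkt}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cg}{{\mathfrak g}}
\newcommand{\ch}{{\mathfrak h}}
\newcommand{\cn}{{\mathfrak n}}
\newcommand{\cD}{{\mathfrak D}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\Aal}{{\mathcal A}_{\rm al}}
\newcommand{\sub}{\subseteq}
\newcommand{\mto}{\mapsto}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
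\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Evol}{Evol}
\DeclareMathOperator{\evol}{evol}
\begin{document}
\begin{center}
{\Large\bf Lie's third theorem for\\[3mm]
tame Fr\'echet--Lie algebras}\vspace{4mm}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{abstract}\noindent
We determine which Lie algebras in Hamilton's tame category belong to tame
(and hence regular) Lie groups. A local group exists if and only if the linear
equation $u'=[u,\gamma]$ is well posed with tame estimates. A global group
exists if and only if, in addition, small null-homotopic paths have small
null-homotopies. The same method integrates subalgebras and constructs
homogeneous spaces. As an application, the locally generated automorphisms of
a quantum spin system form a Fr\'echet--Lie group, as proposed by Kapustin
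and Sopenko.
\end{abstract}
{\footnotesize {\em Classification}: 22E65 (primary); 17B65, 46A61, 58C15, 82B10.}\\[6mm]
{\bf Introduction and statement of the main results}\\[3mm]
Let $I:=[0,1]$. A Lie group $G$ modelled on a locally convex space, with Lie
algebra $\cg=L(G)$, is \emph{regular} if the equation $\eta'=\eta\gamma$,
$\eta(0)=1$ has a solution for every smooth $\gamma\colon I\to\cg$, and
$\evol(\gamma):=\eta(1)$ depends smoothly on~$\gamma$. Simply connected
regular Lie groups are determined by their Lie algebras~\cite{Mil}.
Gl\"ockner and Neeb~\cite{GN} derived the regularity of the unit group of a
Mackey-complete continuous inverse algebra from an estimate for iterated
products, and Han and Saluta~\cite{HS} showed that completeness alone is not
enough.

These results start from a given group. Behind them lies the question of which
Lie algebras belong to a regular Lie group at all. The integration of Lie
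algebras and of subalgebras are the fundamental problems (FP3) and (FP2)
of~\cite{Nee}. For Banach--Lie algebras, local groups were constructed by
Birkhoff~\cite{Bir}, and the global obstruction was found by van Est and
Korthagen~\cite{EK}. The theory extends to locally exponential Lie algebras
(see \cite{Nee}, \cite{Book}). It uses the exponential function as a chart,
which is impossible already for the diffeomorphism group of the circle.

We solve both problems in the category of the Nash--Moser theorem~\cite{Ham},
which contains all Banach--Lie groups as well as the diffeomorphism groups of
compact manifolds. A \emph{tame Lie algebra} is a tame Fr\'echet space
$(\cg,(\|.\|_n)_{n\geq0})$ with a tame Lie bracket. A \emph{tame Lie group} is
a tame manifold with smooth tame group operations (see Section~\ref{prep}).
For $\gamma\in C(I,\cg)$, put $\|\gamma\|_n:=\max_t\|\gamma(t)\|_n$.
Our first condition concerns a linear equation.
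\begin{itemize}
\item[($*$)] \emph{There are $r\in\N$, $\ve>0$ and constants $C_n$ such that,
for all $v\in\cg$ and $\gamma\in C(I,\cg)$ with $\|\gamma\|_r<\ve$, the problem
\[
u'(t)=[u(t),\gamma(t)],\qquad u(0)=v
\]
has a unique solution $u\in C^1(I,\cg)$, and
\[
\|u\|_n\leq C_n\big(\|v\|_{n+r}+\|\gamma\|_{n+r}\|v\|_r\big)\quad\mbox{for all $n$.}
\]}
\end{itemize}
If ($*$) holds, then there is a unique solution $u(t)=:R_\gamma(t)v$ for every
$\gamma\in C(I,\cg)$. Moreover, the problem $w'=\xi+[w,\gamma]$, $w(0)=0$ has
a unique solution $w=:\Theta_\gamma\xi$ for each $\xi\in C(I,\cg)$
(Lemma~\ref{propag}). A smooth curve $(\gamma_s)_{s\in I}$ in $C(I,\cg)$ is
called a \emph{homotopy} if
\[
(\Theta_{\gamma_s}\partial_s\gamma_s)(1)=0\quad\mbox{for all $s\in I$.}
\]
When a group is at hand, this says that $\evol(\gamma_s)$ is constant. A path
is \emph{null-homotopic} if a homotopy joins it to~$0$. Our second condition is:
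\begin{itemize}
\item[($**$)] \emph{For each $0$-neighbourhood $O\sub C(I,\cg)$, there is a
$0$-neighbourhood $O'$ such that every null-homotopic $\gamma\in O'$ is joined
to $0$ by a homotopy inside~$O$.}
\end{itemize}
\head{Theorem A.} \emph{Let $\cg$ be a tame Lie algebra.
\begin{itemize}
\item[\rm(a)] $\cg$ is the Lie algebra of a tame local Lie group if and only
if $(*)$ holds.
\item[\rm(b)] $\cg$ is the Lie algebra of a tame Lie group if and only if
$(*)$ and $(**)$ hold. Any such group is regular.
\item[\rm(c)] If $(*)$ holds and $(**)$ fails, then $\cg$ is not the Lie
algebra of any regular Lie group, tame or not.
\end{itemize}}
Condition ($**$) can often be read off from the bracket. Following~\cite{Vog},
call a continuous seminorm $\nu$ \emph{dominating} if for each $s$ there are
$k$ and $C$ such that $\|x\|_s^2\leq C\nu(x)\|x\|_k$ for all~$x$.

\head{Corollary.} \emph{Let $\cg$ be a tame Lie algebra satisfying $(*)$.
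Assume that $\nu(x):=\sup_{v\in B}\|[x,v]\|_m$ is dominating for some $m$ and
some bounded set $B\sub\cg$. Then
$\{R_\gamma(1)\colon\gamma\in C(I,\cg)\}\sub\Aut(\cg)$ is a tame Lie group
with Lie algebra~$\cg$.}\medskip

A subgroup $H$ of a tame Lie group is a \emph{split tame Lie subgroup} if
some tame chart around $1$ identifies it locally with a tame direct summand
of the modelling space.

\head{Theorem B.} \emph{Let $G$ be a tame Lie group with Lie algebra~$\cg$.
\begin{itemize}
\item[\rm(a)] Let $\ch\sub\cg$ be a closed subalgebra which is a tame space
in the induced grading. There is a tame Lie group $H$ with an injective
smooth homomorphism $H\to G$ inducing the inclusion $\ch\to\cg$ if and only
if $\Ad(\exp y)\ch\sub\ch$ for all $y\in\ch$.
\item[\rm(b)] If $H\sub G$ is a split tame Lie subgroup, then $G/H$ is a tame
manifold and $G\to G/H$ is a smooth tame principal bundle. If $H$ is also
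normal, then $G/H$ is a tame Lie group.
\end{itemize}}
Kapustin and Sopenko~\cite{KS} associate to a quantum spin system the
Fr\'echet--Lie algebra $\cD$ of uniformly almost local derivations, that is,
of Hamiltonians with rapidly decaying interactions. The time evolutions of
paths in $\cD$ are called \emph{locally generated automorphisms}. In
\cite[Remark~3.3]{KS}, it is proposed that these form a Fr\'echet--Lie group
integrating~$\cD$. We confirm this (see Section~\ref{spin} for the definitions).

\head{Theorem C.} \emph{The locally generated automorphisms of a quantum spin
system on $\Z^d$ form a regular tame Lie group with Lie algebra~$\cD$.}

\head{Remark A.} All results rest on one construction. Let $x=\sum_j\Delta_jx$
be a Littlewood--Paley decomposition of $x\in\cg$. We replace $\exp x$ by
\begin{equation}\label{product}
\Phi(x)=\lim_{j\to\infty}\exp(\Delta_0x)\exp(\Delta_1x)\cdots\exp(\Delta_jx).
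\end{equation}
In the left logarithmic derivative of $\Phi$, the variation of the $j$-th
factor is transported only by the later factors, and these approach $1$ faster
than any power of the frequency. Hence this derivative differs from the
identity by a small \emph{smoothing} operator. It can be inverted by Neumann's
series, as in a continuous inverse algebra, and it is defined before any
group is known.

Products of exponentials were used as charts in infinite dimensions by
Robart~\cite{Ro1}. The ordering by frequency is borrowed from paradifferential
calculus (\cite{Bon}, \cite{Ali}). Integration by means of paths modulo
homotopy is classical (\cite{Swi}, \cite{DK}, \cite{CF}). It was pursued beyond
Banach spaces by Leslie~\cite{Le2} and Robart~\cite{Ro2}, and the path group
of $\cD$ appears in~\cite{KS}. What we add to that method is a chart for the
quotient.

\head{Remark B.} Earlier Frobenius theorems beyond Banach spaces (\cite{Omo},
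\cite{Le1}, \cite{Eft}) impose additional analytic conditions on the
distribution or on the equations for its leaves. The conclusion of
Theorem~B\,(b) serves as a hypothesis in the theory of slices (see
\cite[Proposition~3.17]{DR}). The criterion for it in
\cite[Theorem~11.3]{DH} assumes that $\exp$ is a local diffeomorphism.

\head{Remark C.} Condition ($*$) fails for $C^\infty(I)\rtimes\R$, with $\R$
acting by differentiation, as solutions are not unique. On the other hand, it
follows from an inequality for the bracket. Let $\cg$ be a tame Lie algebra
which consists of the smooth vectors of a self-adjoint operator $\Lambda\geq1$
on a Hilbert space, graded by
$\langle x,y\rangle_n=\langle\Lambda^nx,\Lambda^ny\rangle$. Assume that
\[
|\langle[v,x],v\rangle_n|\leq
C_n\big(\|x\|_r\|v\|_n+\|x\|_{n+r}\|v\|_0\big)\|v\|_n\quad\mbox{for all $n$, $x$, $v$.}
\]
Let $S_k$ be the spectral projection for $[1,k]$, and solve
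$u_k'=S_k[u_k,\gamma]$, $u_k(0)=S_kv$ in the Hilbert space $S_k\cg$. If
$\|\gamma\|_r<1$, Gronwall's lemma gives the estimate in ($*$) for $u_k$,
uniformly in~$k$. Hence $\|u_k'-[u_k,\gamma]\|_0=O(1/k)$. The inequality for
$n=0$ now shows that $(u_k)$ is a Cauchy sequence for $\|.\|_0$, and that
solutions are unique. By interpolation, $(u_k)$ converges in all norms. Its
limit is the solution required in~($*$).

\head{Remark D.} For Banach--Lie algebras, ($*$) is automatic, and so ($**$)
is equivalent to the discreteness of the period group of~\cite{EK}, a
subgroup of the centre. For tame Lie algebras, ($**$) can fail \emph{although
the centre is trivial}. Identify ${\mathfrak{su}}(2)$ with $(\R^3,\times)$,
and let $\cg$ consist of all sequences $x_j=(w_j,c_j)\in\R^2\times\R$ with
\[
\|x\|_n:=\sup\nolimits_{j\geq1}\big(j^n|w_j|+|c_j|/j\big)<\infty\quad\mbox{for all $n$.}
\]
With the componentwise bracket, this is a tame Lie algebra with trivial
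centre. If $u'=[u,\gamma]$ holds componentwise and $u(0)=v$, then
$|u_j(t)|=|v_j|\leq j\|v\|_0$. The $c$-part of $\gamma_j$ merely rotates the
$w$-part of $u_j$. Hence
$\|u(t)\|_n\leq2\|v\|_n+\|\gamma\|_{n+1}\|v\|_0$. By the equation, $u$ is
Lipschitz and then $C^1$ as a curve in $\cg$, so ($*$) holds. Let $z_j\in\cg$
have $(0,4\pi)$ as its $j$-th and only non-zero entry. In a regular Lie group
with Lie algebra $\cg$, the $j$-th factor would integrate to a homomorphism
from ${\rm SU}(2)$, giving $\exp z_j=1$. Since $z_j\to0$, this contradicts
Lemma~\ref{isol}.

\head{Remark E.} We leave two questions open:
\begin{itemize}
\item[(a)] Does every closed Lie algebra of vector fields on a compact manifold
which is invariant under its own flows integrate to a regular Lie group, even
if it is not a tame space?
\item[(b)] Can ($**$) be expressed through a period homomorphism in general?
\end{itemize}

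\section{Notation and preparatory results}\label{prep}
The lemmas of this section are routine. Their proofs are given in Appendix~A.

\head{Basic notation.} Smoothness is understood as in \cite{Ham} and
\cite{Mil}. Constants $C$ may change from line to line and may depend on the
indices of the seminorms. The left logarithmic derivative of a map $f$ into a
Lie group is $\delta f_x(v):=f(x)^{-1}df(x)v$. It satisfies
\begin{equation}\label{rule}
\delta(fg)=\Ad(g)^{-1}\delta f+\delta g,\qquad\delta(f^{-1})=-\Ad(f)\delta f.
\end{equation}
\head{Tame spaces and maps.} A \emph{graded} Fr\'echet space comes with an
increasing sequence of seminorms defining its topology. A continuous map $f$
between open subsets of such spaces is \emph{tame} if each point has a
neighbourhood on which $\|f(x)\|_n\leq C_n(1+\|x\|_{n+r})$ for some $r$ and
all~$n$. It is \emph{smooth tame} if it is smooth and all $d^kf$ with $k\geq0$
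are tame. For a Banach space $X$, let $\Sigma(X)$ be the space of sequences
$(x_j)_{j\geq0}$ in $X$ such that all norms $\sum_je^{nj}\|x_j\|$ are finite.
A graded space $E$ is \emph{tame} if there are tame linear maps
$L\colon E\to\Sigma(X)$ and $M\colon\Sigma(X)\to E$ with $ML=\id$.

We then use the grading $\|x\|_n:=\|Lx\|_n$, which is tamely equivalent to the
given one. This change does not affect~($*$). By the Cauchy--Schwarz
inequality, $\|x\|_s^2\leq\|x\|_0\|x\|_{2s}$, so $\|.\|_0$ is dominating. The
image of a tame linear projection of $E$ is called a \emph{tame direct
summand}, and is a tame space. A \emph{tame local Lie group} is a germ at $0$
of a smooth tame multiplication and inversion on a tame space which satisfy
the group axioms near the identity element~$0$.

We need the following facts from \cite[II.2, II.3.1.1 and III.1.1.1]{Ham}.
\begin{itemize}
\item[(T1)] Compositions of (smooth) tame maps are (smooth) tame. If
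$(x,v)\mto f(x)v$ is tame and linear in $v$, then
$\|f(x)v\|_n\leq C(\|v\|_{n+r}+\|x\|_{n+r}\|v\|_r)$ for all~$v$, locally
in~$x$. A tame bracket satisfies
$\|[x,y]\|_n\leq C(\|x\|_{n+r}\|y\|_r+\|x\|_r\|y\|_{n+r})$ for some~$r$.
\item[(T2)] If $(x,v)\mto f(x)v$ is a smooth tame family of bijective linear
maps and $(x,v)\mto f(x)^{-1}v$ is tame, then the latter map is smooth tame.
We call such a family \emph{tamely invertible}.
\item[(T3)] (Nash--Moser theorem.) If $f$ is a smooth tame map between open
subsets of tame spaces and the family $df(x)$ is tamely invertible, then $f$
is locally invertible, with smooth tame local inverses.
\end{itemize}
\head{Function spaces.} We grade $C^1(I,E)$ by $\|\eta\|_n+\|\eta'\|_n$. Let
$C^1_0(I,E)$ be the subspace on which $\eta(0)=0$, and put
$(J\xi)(t):=\int_0^t\xi(s)\,ds$.
\begin{la}\label{push}
If $E$ is tame, then $J\colon C(I,E)\to C^1_0(I,E)$ is a tame isomorphism of
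tame spaces. If $f\colon U\to F$ is smooth tame, then so is the map
$C^k(I,U)\to C^k(I,F)$, $\eta\mto f\circ\eta$, for $k\in\{0,1\}$.
\end{la}
\head{Differential equations.} Brackets of paths are taken pointwise.
\begin{la}\label{propag}
Let $\cg$ be a tame Lie algebra satisfying $(*)$. For $\gamma\in C(I,\cg)$,
$s\in I$ and $v\in\cg$, the problem $u'=[u,\gamma]$, $u(s)=v$ has a unique
solution $u(t)=R_\gamma(t,s)v$ on~$I$. Put $R_\gamma(t):=R_\gamma(t,0)$.
\begin{itemize}
\item[\rm(a)] $R_\gamma(t,s)=R_\gamma(t)R_\gamma(s)^{-1}$ is an automorphism
of~$\cg$. If $\|\gamma\|_r<\ve$, then $R_\gamma(t,s)v$ obeys the estimate
in~$(*)$, with the norms of $\gamma$ taken over the interval between $s$
and~$t$.
\item[\rm(b)] The paths $R_\gamma^{\pm1}\zeta\colon t\mto
R_\gamma(t)^{\pm1}\zeta(t)$ in $C(I,\cg)$ are smooth tame functions of
$(\gamma,\zeta)\in C(I,\cg)^2$.
\item[\rm(c)] $\Theta_\gamma\xi:=R_\gamma JR_\gamma^{-1}\xi$ is the unique
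solution of $w'=\xi+[w,\gamma]$, $w(0)=0$, and
\begin{equation}\label{dR}
\partial_h|_{h=0}\,R_{\gamma+h\xi}\zeta=[R_\gamma\zeta,\Theta_\gamma\xi].
\end{equation}
\end{itemize}
\end{la}
\begin{la}\label{evo}
Let $G$ be a tame local Lie group with Lie algebra~$\cg$. Then $\cg$
satisfies~$(*)$. For $\gamma$ near $0$ in $C(I,\cg)$, the problem
$\delta\eta=\gamma$, $\eta(0)=1$ has a $C^1$-solution $\eta=\Evol(\gamma)$
which is a smooth tame function of~$\gamma$. Moreover,
\begin{equation}\label{devol}
R_\gamma(t)=\Ad(\eta(t))^{-1},\qquad
\delta(\evol)_\gamma(\xi)=(\Theta_\gamma\xi)(1).
\end{equation}
Every tame Lie group is regular.
\end{la}
\begin{la}\label{stable}
Let $G$ be a tame Lie group and $\ch\sub L(G)$ be a closed subalgebra with
$\Ad(\exp y)\ch\sub\ch$ for all $y\in\ch$. Then $R_\gamma(t,s)\ch=\ch$ for all
$\gamma\in C(I,\ch)$. In particular, $\ch$ satisfies~$(*)$.
\end{la}
\head{Isolated zeros.} Dominating norms enter through the following lemma.
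\begin{la}\label{isol}
Let $U$ be an open $0$-neighbourhood in a graded Fr\'echet space, $Z$ and $F$
be locally convex spaces, and $p$ be a continuous seminorm on~$F$.
\begin{itemize}
\item[\rm(a)] If $f\colon U\to F$ is smooth, $f(0)=0$ and $p\circ df(0)$ is
dominating, then $0$ is an isolated zero of~$f$.
\item[\rm(b)] Let $U\times Z\to F$, $(x,v)\mto f_v(x)$ be smooth and linear
in~$v$, with $f_v(0)=0$. If $B\sub Z$ is bounded and
$\nu:=\sup_{v\in B}p\circ df_v(0)$ is dominating, then $0$ is isolated among
the common zeros of the $f_v$, $v\in B$.
\end{itemize}
\end{la}

\section{Paths ordered by frequency}
\begin{numba}\label{gamma}
Let $\cg$ be a tame space, with $L$ and $M$ as above. Let $\pi_j$ be the
projection of $\Sigma(X)$ onto its $j$-th component, and $\Delta_j:=M\pi_jL$.
Then $x=\sum_j\Delta_jx$. If $LM$ is tame of degree~$c$, then
\[
\|\Delta_jx\|_m\leq C\|\pi_jLx\|_{m+c}\leq Ce^{(m-k+c)j}\|x\|_k
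\quad\mbox{for all $m,k\geq0$,}
\]
with $C$ independent of~$j$. Let $I_j:=[1-2^{-j},1-2^{-j-1}]$, and let $\rho_j$
be the tent function on $I_j$ with integral~$1$ and height $2^{j+2}$. Define
\[
(\Gamma x)(t):=\rho_j(t)\Delta_jx\quad\mbox{for $t\in I_j$,}\qquad(\Gamma x)(1):=0.
\]
For any $r\geq c+1$, we have
\begin{equation}\label{freq}
\|(\Gamma x)(t)\|_m\leq Ce^{(m-k+r)j}\|x\|_k\quad\mbox{for $t\in I_j$ and $m,k\geq0$.}
\end{equation}
Taking $k>m+r$, we see that $\Gamma x$ is continuous at~$1$. Taking $k=m+r$,
we see that $\Gamma\colon\cg\to C(I,\cg)$ is a tame linear map. By
construction, $\int_0^1(\Gamma x)(t)\,dt=x$.
\end{numba}
If $\cg$ is a tame Lie algebra satisfying ($*$), we put
\[
\kappa_xv:=(\Theta_{\Gamma x}\Gamma v)(1)=\int_0^1R_{\Gamma x}(1,t)\,(\Gamma v)(t)\,dt
\qquad(x,v\in\cg).
\]
By Lemma~\ref{propag}, this is a smooth tame family of linear maps.
\begin{prop}[Smoothing Estimate]\label{key}
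Let $\cg$ be a tame Lie algebra satisfying~$(*)$.
\begin{itemize}
\item[\rm(a)] There are $r\in\N$ and a $0$-neighbourhood $U\sub\cg$ such that
\[
\|\kappa_xv-v\|_n\leq C_n\|x\|_{n+6r}\|v\|_0\quad
\mbox{for all $x\in U$, $v\in\cg$ and $n\geq0$.}
\]
\item[\rm(b)] Let $F$ be a tame space and $i\colon F\to\cg$,
$q\colon\cg\to F$ be tame linear maps with $qi=\id$. Then the family
$q\kappa_{ix}i$ is tamely invertible for $x$ in a $0$-neighbourhood of~$F$.
In particular, $\kappa_x$ is tamely invertible near~$0$.
\end{itemize}
\end{prop}
\begin{proof}
(a) Choose $r$ large enough for ($*$), for (\ref{freq}) and for the bracket
estimate in (T1). Let $\gamma:=\Gamma x$, where $\|x\|_{3r}$ is so small that
$\|\gamma\|_{2r}<\min\{\ve,1\}$. Fix $t\in I_j$ and put
\[
z:=(\Gamma v)(t),\qquad u(s):=R_\gamma(s,t)z,\qquad
b_m:=\max_{s\geq t}\|\gamma(s)\|_m.
\]
For $s\geq t$, Lemma~\ref{propag}\,(a) gives
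\[
\|u(s)\|_{n+r}\leq C(\|z\|_{n+2r}+b_{n+2r}\|z\|_r),\qquad
\|u(s)\|_r\leq C\|z\|_{2r}.
\]
Since $u(1)-z=\int_t^1[u(s),\gamma(s)]\,ds$ and $b_r\leq1$, it follows that
\begin{equation}\label{tail}
\|R_\gamma(1,t)z-z\|_n\leq C\big(\|z\|_{n+2r}\,b_r+\|z\|_{2r}\,b_{n+2r}\big).
\end{equation}
Apply (\ref{freq}) to $v$ with $k=0$. Apply it also to $x$ with $k=n+6r$, on
each of the intervals $I_j,I_{j+1},\ldots$. This yields
\begin{align*}
\|z\|_{n+2r}&\leq Ce^{(n+3r)j}\|v\|_0,& b_r&\leq Ce^{-(n+4r)j}\|x\|_{n+6r},\\
\|z\|_{2r}&\leq Ce^{3rj}\|v\|_0,& b_{n+2r}&\leq Ce^{-3rj}\|x\|_{n+6r}.
\end{align*}
Thus the right-hand side of (\ref{tail}) is at most $C\|x\|_{n+6r}\|v\|_0$,
with $C$ independent of $j$ and~$t$. Integration over $t$ proves~(a).

(b) Put $K_x:=\id-q\kappa_{ix}i=q(\id-\kappa_{ix})i$. By (a), there is $s$
such that $\|K_xv\|_n\leq C_n\|x\|_{n+s}\|v\|_s$ for all $n$, all $v$ and all
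$x$ in some $0$-neighbourhood. Shrink it so that $C_s\|x\|_{2s}\leq\frac12$.
Then $\|K_x^kv\|_s\leq2^{-k}\|v\|_s$ and hence
\[
\|K_x^{k+1}v\|_n\leq2^{-k}C_n\|x\|_{n+s}\|v\|_s\quad\mbox{for all $k,n\geq0$.}
\]
Therefore $\sum_{k\geq0}K_x^kv$ converges in each norm, locally uniformly in
$(x,v)$. The sum is continuous and inverts $\id-K_x$, and its $n$-th norm is
at most $\|v\|_n+2C_n\|x\|_{n+s}\|v\|_s$. Now (T2) applies.
\end{proof}
\begin{prop}[Canonical Coordinates]\label{coord}
If $G$ is a tame Lie group, then $\Phi:=\evol\circ\Gamma$ maps a
$0$-neighbourhood of $L(G)$ diffeomorphically onto an identity neighbourhood
of~$G$. Both $\Phi$ and its inverse are smooth tame, and $\Phi$ is given by
{\rm(\ref{product})}.
\end{prop}
\begin{proof}
We have $\delta\Phi_x=\kappa_x$ by (\ref{devol}), so Proposition~\ref{key} and
(T3) apply. The finite product in (\ref{product}) is the value of
$\Evol(\Gamma x)$ at the right endpoint of~$I_j$.
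\end{proof}

\section{Foliations by cosets}
\begin{numba}\label{setting}
Let $G$ be a tame Lie group with Lie algebra $\cg$, and let $F$, $i$, $q$ be
as in Proposition~\ref{key}\,(b). Assume that the tame direct summand
$\ch:=\ker q$ is a subalgebra with $\Ad(\exp y)\ch\sub\ch$ for all $y\in\ch$.
A \emph{transversal} is a smooth tame map $\sigma$ from a $0$-neighbourhood of
$F$ to $G$ such that $\sigma(0)=1$ and the family $q\circ\delta\sigma_x$ is
tamely invertible. By Proposition~\ref{key}\,(b), $\Phi\circ i$ is a
transversal near~$0$.

By Lemma~\ref{stable}, $\ch$ is a tame Lie algebra satisfying~($*$). Let
$\Gamma^\ch$ and $\kappa^\ch$ be the associated maps, and put
$\tau:=\evol_G\circ\,\Gamma^\ch$. For $y$ near $0$ in~$\ch$, Lemma~\ref{stable}
and (\ref{devol}) give
\begin{equation}\label{tau}
\Ad(\tau(y))\ch=\ch,\qquad\delta\tau_y=\kappa^\ch_y\colon\ch\to\ch.
\end{equation}
\end{numba}
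\begin{prop}[Frobenius Theorem]\label{frob}
Let $\sigma$ be a transversal. For all sufficiently small convex open
$0$-neighbourhoods $U\sub F$ and $V\sub\ch$, the map
\[
\psi\colon U\times V\to G,\qquad\psi(x,y):=\sigma(x)\tau(y)
\]
is a diffeomorphism onto an open set $O$, smooth tame in both directions. Let
$\pi\colon O\to U$ be the first component of $\psi^{-1}$. A smooth curve $c$
in $O$ has $\ch$-valued logarithmic derivative if and only if $\pi\circ c$ is
constant.
\end{prop}
\begin{proof}
Put $T_y:=\Ad(\tau(y))$. By (\ref{rule}) and (\ref{tau}),
\[
\delta\psi_{(x,y)}(v,w)=T_y^{-1}\delta\sigma_x(v)+\kappa^\ch_yw.
\]
Applying $qT_y$, we see that the equation $\delta\psi_{(x,y)}(v,w)=z$ forces
\[
v=(q\circ\delta\sigma_x)^{-1}qT_yz.
\]
For this $v$, the vector $z-T_y^{-1}\delta\sigma_x(v)$ lies in~$\ch$. By
Proposition~\ref{key}, applied to~$\ch$, the equation therefore has a unique
solution for small $x$ and~$y$, with
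\[
w=(\kappa^\ch_y)^{-1}\big(z-T_y^{-1}\delta\sigma_x(v)\big).
\]
Both $v$ and $w$ are smooth tame functions of $(x,y,z)$, so (T3) gives the
first assertion. The second follows because $v=0$ if and only if $z\in\ch$.
\end{proof}
\begin{la}\label{quot}
In this situation, let $K\sub G$ be a subgroup with $K\cap O=\tau(V)$. Then
$G/K$ is a tame manifold, parametrized near $K$ by $x\mto\sigma(x)K$, and
$G\to G/K$ is a smooth tame principal bundle. If $K$ is normal, then $G/K$ is
a tame Lie group.
\end{la}
\begin{proof}
Since $K\cap O=\pi^{-1}(0)$, the subgroup $K$ is a submanifold. It is locally
closed and hence closed, so $G/K$ is Hausdorff. Choose an open
$0$-neighbourhood $U_1\sub U$ with $\sigma(U_1)^{-1}\sigma(U_1)\sub O$. If
$x,x'\in U_1$ and $\sigma(x)K=\sigma(x')K$, then $\psi(x',0)=\psi(x,y)$ for
some $y\in V$, whence $x=x'$. For open $W\sub U_1$, the set
$\sigma(W)K=\psi(W\times V)K$ is open. Thus $x\mto\sigma(x)K$ is an open
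embedding of $U_1$ in~$G/K$.

The map $\tilde\pi\colon\sigma(U_1)K\to U_1$, $\sigma(x)k\mto x$ is smooth
tame, since it agrees with $a\mto\pi(ak_0^{-1})$ near $\sigma(x_0)k_0$. The
parametrizations $x\mto g\sigma(x)K$ with $g\in G$ therefore have smooth tame
transition maps $x\mto\tilde\pi(g_1^{-1}g_2\sigma(x))$. The map
$a\mto(\tilde\pi(a),\sigma(\tilde\pi(a))^{-1}a)$ and its translates are smooth
tame local trivializations. If $K$ is normal, the operations of $G/K$ are
locally composed of sections, the operations of $G$, and the quotient map.
Hence they are smooth tame.
\end{proof}

\section{Proof of Theorems A and B}
Let $\cg$ be a tame Lie algebra satisfying~($*$). On $P:=C(I,\cg)$, define
\[
\gamma*\chi:=R_\chi\gamma+\chi.
\]
\begin{la}\label{path}
$(P,*)$ is a tame Lie group. The map $J$ identifies $L(P)$ with
$C^1_0(I,\cg)$, endowed with the pointwise bracket. The left Maurer--Cartan
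form at $\gamma$ is then $\Theta_\gamma$, and $\Ad(\gamma)^{-1}w=R_\gamma w$.
\end{la}
\begin{proof}
As $R_\chi(t)$ is an automorphism, $u=R_\chi R_\gamma v$ solves
$u'=[u,\gamma*\chi]$. Hence $R_{\gamma*\chi}=R_\chi R_\gamma$, which gives
associativity. The neutral element is~$0$, and $-R_\gamma^{-1}\gamma$ is a
left inverse of~$\gamma$. So $P$ is a group, and its operations are smooth
tame by Lemma~\ref{propag}\,(b).

Let $w=J\xi$. By (\ref{dR}), the derivative at $0$ of left translation by
$\gamma$ takes $\xi$ to $\zeta=w'+[\gamma,w]$. Thus $w=\Theta_\gamma\zeta$.
The derivative of right translation takes $\xi$ to $R_\gamma\xi$, whence
$\Ad(\gamma)^{-1}w=\Theta_\gamma R_\gamma\xi=R_\gamma w$. Differentiating this
at $\gamma=0$ with the help of (\ref{dR}), we obtain the pointwise bracket.
\end{proof}
\begin{numba}\label{setP}
The evaluation $\ev_1\colon L(P)\to\cg$, $w\mto w(1)$ is a homomorphism of
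Lie algebras, with the tame right inverse $J\Gamma$. Its kernel $\cn$ is
invariant under $\Ad(P)$. Homotopies are precisely the smooth curves in $P$
with $\cn$-valued logarithmic derivative. By (\ref{rule}), pointwise products
and inverses of homotopies are homotopies. Constant curves are homotopies as
well. Hence the null-homotopic paths form a normal subgroup $N$ of~$P$.

We are in the situation of \ref{setting}, with $P$, $\cn$, $\cg$ and $\ev_1$
in place of $G$, $\ch$, $F$ and~$q$. Since
$\ev_1\circ\,\delta\Gamma_x=\kappa_x$, Proposition~\ref{key} shows that
$\Gamma\colon\cg\to P$ is a transversal near~$0$. Proposition~\ref{frob}
provides
\[
\psi\colon U\times V\to O,\quad\psi(x,y)=\Gamma x*\tau(y),\qquad\mbox{and}\qquad
\pi\colon O\to U.
\]
For $y\in V$, the curve $s\mto\tau(sy)$ is a homotopy, so $\tau(V)\sub N$.
The derivative of $\pi$ at $0$ is $\ev_1$, since it vanishes on $\cn$ and
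$\pi\circ\Gamma=\id$ on~$U$.
\end{numba}
\begin{la}\label{global}
{\rm(a)} Condition $(**)$ holds if and only if $0$ is isolated in
$\Gamma^{-1}(N)$.
\begin{itemize}
\item[\rm(b)] Let $K\supseteq N$ be a normal subgroup of $P$ such that $0$ is
isolated in $\Gamma^{-1}(K)$. Then $P/K$ is a tame Lie group with Lie
algebra~$\cg$.
\item[\rm(c)] Let $\cg$ be a subalgebra of $L(G)$ with the induced topology,
where $G$ is regular. Then there is a smooth homomorphism $E\colon P\to G$
with $L(E)=\ev_1$, and $K:=\ker E$ satisfies the hypotheses of~{\rm(b)}.
\end{itemize}
\end{la}
\begin{proof}
(b) We have $\psi(x,y)\in K$ if and only if $\Gamma x\in K$. Hence
$K\cap O=\tau(V)$ if $U$ is small, and Lemma~\ref{quot} applies. In the chart
given there, the quotient homomorphism is $\pi$ near~$0$. Its derivative
$\ev_1$ is surjective, so the bracket of $L(P/K)$ is that of~$\cg$.

(a) If $0$ is isolated in $\Gamma^{-1}(N)$, then $N\cap O=\tau(V)$ for all
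small $U$ and~$V$, and the homotopies $s\mto\tau(sy)$ stay in~$O$. As these
sets $O$ form a basis of $0$-neighbourhoods, ($**$) follows. Conversely,
assume~($**$). If $x$ is small and $\Gamma x\in N$, then a homotopy inside $O$
joins $\Gamma x$ to~$0$. Since $\pi$ is constant along it, $x=\pi(\Gamma x)=0$.

(c) Every continuous homomorphism from the Lie algebra of a simply connected
Lie group to that of a regular Lie group integrates \cite[Theorem~8.1]{Mil}.
As $P$ is contractible, $E$ exists. Its logarithmic derivative vanishes along
homotopies, so $N\sub\ker E$. Choose a chart $\phi$ of $G$ with $\phi(1)=0$
and $d\phi(1)=\id$, and a continuous seminorm $p$ on $L(G)$ with
$p\geq\|.\|_0$ on~$\cg$. The derivative of $\phi\circ E\circ\Gamma$ at $0$ is
the inclusion of~$\cg$, and $p|_\cg$ is dominating. By Lemma~\ref{isol}\,(a),
$0$ is isolated in $\Gamma^{-1}(\ker E)$.
\end{proof}
\noindent{\bf Proof of Theorem A.}
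(a) Condition ($*$) is necessary by Lemma~\ref{evo}. Conversely, assume ($*$)
and use the notation of~\ref{setP}. Choose $O_1=\psi(U_1\times V_1)$, with
$U_1$ and $V_1$ convex open $0$-neighbourhoods, such that $O_1*O_1\sub O$ and
$O_1^{-1}\sub O$. For $x,x'\in U_1$, put
\[
m(x,x'):=\pi(\Gamma x*\Gamma x'),\qquad\iota(x):=\pi((\Gamma x)^{-1}).
\]
These maps are smooth tame. Let $a=\psi(x,y)$ and $b=\psi(x',y')$ lie
in~$O_1$. The curves $s\mto\psi(x,sy)*\psi(x',sy')$ and
$s\mto\psi(x,sy)^{-1}$ are homotopies in~$O$, so $\pi$ is constant along them.
Therefore
\[
\pi(a*b)=m(\pi(a),\pi(b)),\qquad\pi(a^{-1})=\iota(\pi(a)).
\]
Since $\pi\circ\Gamma=\id$, the group axioms pass from $P$ to $m$ and $\iota$
near~$0$. For instance, $m(m(x,x'),x'')$ and $m(x,m(x',x''))$ both equal
$\pi(\Gamma x*\Gamma x'*\Gamma x'')$. Finally, $\pi$ is a local homomorphism
with derivative $\ev_1$, so the Lie algebra of the local group is~$\cg$.

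(c) If $\cg=L(G)$ with $G$ regular, then ($**$) holds by parts (c) and (a) of
Lemma~\ref{global}.

(b) If ($*$) and ($**$) hold, then $P/N$ is a tame Lie group with Lie algebra
$\cg$, by parts (a) and (b) of Lemma~\ref{global}. The converse and the
regularity follow from Lemma~\ref{evo} and~(c).\Punkt

\noindent{\bf Proof of the Corollary.}
The map $\gamma\mto R_\gamma(1)^{-1}$ is a homomorphism $P\to\Aut(\cg)$, whose
image is the set in question. By (\ref{dR}), it is constant along homotopies,
so its kernel $K$ contains~$N$. Put $f_v(x):=R_{\Gamma x}(1)v-v$. Then
$df_v(0)x=[v,x]$, again by~(\ref{dR}). Hence $0$ is isolated in
$\Gamma^{-1}(K)$ by Lemma~\ref{isol}\,(b), and Lemma~\ref{global}\,(b)
applies.\Punkt

\noindent{\bf Proof of Theorem B.}
(a) If $H$ exists, then it is regular, and $\Ad_G(\exp_Gy)$ restricts to
$\Ad_H(\exp_Hy)$ for $y\in\ch$. Conversely, the invariance implies that $\ch$
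satisfies ($*$), by Lemma~\ref{stable}. Apply parts (c) and (b) of
Lemma~\ref{global} to~$\ch$. Then $H:=P/\ker E$ is a tame Lie group with Lie
algebra~$\ch$. The injective homomorphism $H\to G$ induced by $E$ is smooth,
as $P\to H$ has smooth local sections. Its derivative is the inclusion.

(b) The group $H$ is a tame Lie group, and $\ch:=L(H)$ is a tame direct summand
which is invariant under $\Ad(H)$. Hence \ref{setting} applies, and we obtain
$\psi$ from Proposition~\ref{frob}. By Proposition~\ref{coord}, applied to
$H$, the set $\tau(V)$ is an identity neighbourhood in~$H$. Since $H$ carries
the induced topology, every $\psi(x,y)\in H$ with $(x,y)$ near $0$ lies in
$\tau(V)=\psi(\{0\}\times V)$, which forces $x=0$. After shrinking $U$
and~$V$, we thus have $H\cap O=\tau(V)$. Now apply Lemma~\ref{quot}.\Punkt

\begin{rem}
If $f$ is a smooth homomorphism of tame Lie groups and $L(f)$ is tame, then
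$f(\Phi(x))=\evol(L(f)\circ\Gamma x)$, so $f$ is smooth tame by
Proposition~\ref{coord}. Combining this with Theorem~A and
\cite[Theorem~8.1]{Mil}, and passing to universal covers, we see that $L$ is
an equivalence from the category of simply connected tame Lie groups to that
of tame Lie algebras satisfying ($*$) and~($**$), with tame morphisms on both
sides.
\end{rem}

\section{Proof of Theorem C}\label{spin}
\begin{numba}
We recall the setting of~\cite{KS}. Each site $k\in\Z^d$ carries a full complex
matrix algebra $\cA_k$, and $\cA$ is the $C^*$-tensor product of these
algebras. For $X\sub\Z^d$, let $E_X\colon\cA\to\cA$ be the normalized partial
trace over the sites in~$X$. The $E_X$ are commuting contractive projections.
We use the maximum norm on~$\Z^d$.

A \emph{brick} $Y$ is a product of $d$ non-empty finite intervals. Let
$\ell(Y)$ be its diameter. A \emph{face} of $Y$ is a subset on which one
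coordinate is maximal, or minimal. Put
\[
Q_Y:=E_{\Z^d\setminus Y}\prod_{X\text{ face of }Y}(\id-E_X).
\]
This projection selects the tensor components whose support has $Y$ as its
smallest enclosing brick. The space $\cD$ consists of all families $F=(F^Y)$
of skew-adjoint elements $F^Y\in Q_Y\cA$ such that
\[
\|F\|_n:=\sup\nolimits_Y(1+\ell(Y))^n\|F^Y\|<\infty\quad\mbox{for all $n$.}
\]
Let $\Aal$ be the Fr\'echet algebra of those $A\in\cA$ whose distance from the
observables supported in $[-L,L]^d$ decays faster than any power of~$L$. The
formula $FA:=\sum_Y[F^Y,A]$ identifies $\cD$ with a Lie algebra of derivations
of~$\Aal$. A path $\gamma\in C(I,\cD)$ generates automorphisms
$\alpha_\gamma(t)$ with $\alpha_\gamma(0)=\id$ and
$\partial_t\alpha_\gamma(t)A=\alpha_\gamma(t)(\gamma(t)A)$. The
\emph{locally generated automorphisms} are the $\alpha_\gamma(1)$.
\end{numba}
\begin{numba}
It is convenient to measure locality by commutators. For $A\in\cA$, put
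\[
c_k(A):=\sup\{\|[a,A]\|\colon a\in\cA_k\mbox{ unitary}\},\quad
|A|_{j,n}:=\sum_{k}(1+|k-j|)^nc_k(A).
\]
As $E_{\{k\}}$ is an average of unitary conjugations, telescoping gives
\begin{equation}\label{tele}
\|A-E_XA\|\leq\sum\nolimits_{k\in X}c_k(A).
\end{equation}
Let $\varrho_j(Y):=\max_{k\in Y}|k-j|$. Some face $X$ of $Y$ lies entirely at
distance $\varrho_j(Y)$ from~$j$, and hence
\begin{equation}\label{brick}
\|Q_YA\|\leq4^d\sum\nolimits_{k\in X}c_k(A)\leq4^d(1+\varrho_j(Y))^{-n}|A|_{j,n}.
\end{equation}
Conversely, if $A$ is supported within distance $\varrho$ of~$j$, then
\begin{equation}\label{ball}
|A|_{j,n}\leq C(1+\varrho)^{n+d}\|A\|.
\end{equation}
By (\ref{tele}) and (\ref{ball}), the norms $\|A\|+|A|_{0,n}$ define $\Aal$
and its topology. For $A\in\Aal$, we have $A=\tr(A)1+\sum_YQ_YA$, with absolute
convergence in~$\Aal$. Below, $r:=4d+2$, and all constants are independent of
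the site~$j$.
\end{numba}
\begin{la}
$\cD$ is a tame Lie algebra.
\end{la}
\begin{proof}
Grouping the bricks according to the integer part of $\log(1+\ell(Y))$
exhibits $\cD$ as a tame direct summand of $\Sigma(X)$, where $X$ is the
Banach space of bounded families. So $\cD$ is a tame space.

Let $F\in\cD$ and $A\in\Aal$. Then $FA=\sum[F^Z,Q_YA]$, summed over all pairs
of intersecting bricks. A site lies in at most $(1+\ell)^{2d}$ bricks of
diameter~$\ell$. Hence at most $C(1+\varrho)^{3d}(1+\ell)^{2d}$ pairs have
$\varrho_j(Y)=\varrho$ and $\ell(Z)=\ell$. The corresponding terms are
supported within distance $\varrho+\ell$ of~$j$. Using (\ref{brick}),
(\ref{ball}) and
$(1+\varrho+\ell)^{n+d}\leq C((1+\varrho)^{n+d}+(1+\ell)^{n+d})$, and summing
over $\varrho$ and~$\ell$, we get
\begin{equation}\label{act}
|FA|_{j,n}\leq C\big(\|F\|_r|A|_{j,n+r}+\|F\|_{n+r}|A|_{j,r}\big).
\end{equation}
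Let $\mathcal C$ be the space of families ${\bf A}=(A_j)_{j\in\Z^d}$ of
traceless skew-adjoint elements such that all norms
$\|{\bf A}\|_n:=\sup_j|A_j|_{j,n}$ are finite. Put
$(\partial{\bf A})^Y:=\sum_jQ_YA_j$. For any fixed $k\in Y$, we have
$\varrho_j(Y)\geq\max\{\ell(Y)/2,|j-k|\}$. So (\ref{brick}) gives
$\|\partial{\bf A}\|_n\leq C\|{\bf A}\|_{n+r}$.

For $F\in\cD$, let $F_j$ be the sum of those $F^Y$ for which $j$ is the lowest
corner of~$Y$. Then $F=\partial(F_j)_j$, and $|F_j|_{j,n}\leq C\|F\|_{n+r}$
by~(\ref{ball}). The derivation $\partial{\bf A}$ is $\sum_j\ad(A_j)$, the sum
converging pointwise in $\Aal$ by the above estimates. Hence
\begin{equation}\label{chain}
[F,\partial{\bf A}]=\partial(FA_j)_j.
\end{equation}
Together with (\ref{act}), this shows that the bracket is tame.
\end{proof}
The next proof uses a linear form of the Lieb--Robinson argument~\cite{LR}.
\begin{la}\label{LRlemma}
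$\cD$ satisfies $(*)$, and
$R_\gamma(t)F=\alpha_\gamma(t)^{-1}\circ F\circ\alpha_\gamma(t)$.
\end{la}
\begin{proof}
Let $\gamma\in C(I,\cD)$. Let $\gamma_L$ be obtained from $\gamma$ by
discarding all bricks not contained in $[-L,L]^d$. Then
$\gamma_L(t)=\ad H(t)$ for a continuous path $H$ of skew-adjoint elements. The
equation $A'=-\gamma_LA$ is solved by inner $*$-automorphisms $\beta_L(t,s)$.

Let $A(t)=\beta_L(t,s)A$, with $t\geq s$, say. Let $H_k$ be the sum of the
terms of $H$ whose brick contains~$k$. For a unitary $a\in\cA_k$, the path
$f(t):=[a,A(t)]$ satisfies
\[
f'=-[H-H_k,f]-[a,[H_k,A(t)]].
\]
The first term generates isometries. As $\gamma(t)^Z$ commutes with $E_Z\cA$,
(\ref{tele}) gives
$\|[\gamma(t)^Z,A(t)]\|\leq2\|\gamma(t)^Z\|\sum_{i\in Z}c_i(A(t))$. Therefore
\[
c_k(A(t))\leq c_k(A)+\int_s^t\sum_iW(k-i)\,c_i(A(t'))\,dt',
\]
where $W(z):=4\sum_{Z\ni0,z}g(\ell(Z))$ and
$g(\ell):=\sup\{\|\gamma(t)^Z\|\colon t\in I,\ \ell(Z)=\ell\}$. Counting
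bricks, we find that $W_n:=\sum_z(1+|z|)^nW(z)\leq C\|\gamma\|_{n+r}$.

Since $c_k(A(t))\leq2\|A\|$, the inequality can be iterated. This bounds the
function $k\mto c_k(A(t))$ by the sum of convolutions
$\sum_{m\geq0}\frac1{m!}W^{*m}*c(A)$. Now
$(1+|z_0+\cdots+z_m|)^n\leq(m+1)^n\sum_i(1+|z_i|)^n$, and thus
\begin{align}
|\beta_L(t,s)A|_{j,n}&\leq\sum_{m\geq0}\frac{(m+1)^n}{m!}
\big(W_0^m|A|_{j,n}+mW_0^{m-1}W_n|A|_{j,0}\big)\notag\\
&\leq C\big(|A|_{j,n}+\|\gamma\|_{n+r}|A|_{j,0}\big).\label{LRest}
\end{align}
Here $C$ depends only on $d$, $n$ and a bound for $\|\gamma\|_r$. The same
holds for $t\leq s$.

In particular, the $\beta_L(t,s)$ are equicontinuous on~$\Aal$. In the sum
leading to (\ref{act}) with $j=0$, only terms with $\varrho+\ell>L$ contribute
to $(\gamma-\gamma_L)(t)A$. So this element tends to $0$ in $\Aal$, uniformly
for $t\in I$ and $A$ in bounded sets. Since
\[
\beta_L(t,s)A-\beta_{L'}(t,s)A=
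\int_s^t\beta_{L'}(t,t')\,(\gamma_{L'}-\gamma_L)(t')\,\beta_L(t',s)A\,dt',
\]
the maps $\beta_L(t,s)$ converge pointwise on $\Aal$, uniformly in $s$
and~$t$. The limits $\beta(t,s)$ are automorphisms which satisfy (\ref{LRest})
and solve $A'=-\gamma A$, and $\beta(0,t)=\beta(t,0)^{-1}$. Hence
$\partial_t\beta(0,t)A=\beta(0,t)(\gamma(t)A)$, that is,
$\beta(0,t)=\alpha_\gamma(t)$.

Given $F\in\cD$, put ${\bf A}(t):=(\beta(t,0)F_j)_j$. By (\ref{LRest}), this
curve is bounded in~$\mathcal C$. By (\ref{act}) and the equations
$A_j'=-\gamma A_j$, it is Lipschitz and then $C^1$ in~$\mathcal C$. By
(\ref{chain}), $u:=\partial{\bf A}$ solves $u'=[u,\gamma]$, $u(0)=F$. If
$\|\gamma\|_r<1$, then (\ref{LRest}) gives
\[
\|u\|_n\leq C\big(\|F\|_{n+2r}+\|\gamma\|_{n+2r}\|F\|_r\big).
\]
Finally, if $u$ is any solution and $A\in\Aal$, then
$\beta(0,t)u(t)\beta(t,0)A$ has derivative~$0$. This proves uniqueness and the
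formula for~$R_\gamma$.
\end{proof}
\noindent{\bf Proof of Theorem C.}
Let $B\sub\cD$ be the bounded set of all $\ad b$, where $b\in\cA_k$ for some
$k$, and $b$ is traceless and skew-adjoint with $\|b\|\leq1$. Put
$\nu(F):=\sup_{v\in B}\|[F,v]\|_r$. For such $b$, the components of
$[F,\ad b]=\ad(Fb)$ are the $Q_Y(Fb)$. They vanish unless $k\in Y$, since
$E_{\{k\}}(Fb)=0$. Hence
\[
\|Fb\|\leq\sum\nolimits_{Y\ni k}\|Q_Y(Fb)\|\leq C\nu(F).
\]
By linearity, $\|Fa\|\leq C\nu(F)$ for all unitaries $a\in\cA_k$.

Given a brick $Y$, let $A\in\cA$ be the sum of all $F^Z$ with
$Z\cap Y\neq\emptyset$. Then $F^Y=Q_YA$, and $c_k(A)\leq C\nu(F)$ for $k\in Y$.
The first inequality in (\ref{brick}) yields
$\|F^Y\|\leq C(1+\ell(Y))^d\nu(F)$. Consequently
\[
\|F\|_s^2\leq C\nu(F)\|F\|_{2s+d},
\]
so $\nu$ is dominating. By the Corollary, the $R_\gamma(1)$ form a tame Lie
group with Lie algebra~$\cD$. It is regular by Lemma~\ref{evo}.

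By Lemma~\ref{LRlemma}, $R_\gamma(1)^{-1}$ is conjugation by
$\alpha:=\alpha_\gamma(1)$. It takes $\ad b$ to $\ad(\alpha b)$. This
determines $\alpha$, because $\alpha$ preserves the trace, $\cA$ has trivial
centre, and the elements $b$ generate~$\cA$. So the group just obtained is
isomorphic to the group of locally generated automorphisms.\Punkt

\appendix
\section{Proofs for the lemmas from Section~\ref{prep}}
{\bf Proof of Lemma~\ref{push}.}
The natural bijection between $C(I,\Sigma(X))$ and $\Sigma(C(I,X))$ is tame in
both directions, of degree at most~$1$. Hence $C(I,E)$ is a tame space. The
assertion about $J$ is clear. The map $f_*\colon\eta\mto f\circ\eta$ on
$C(I,U)$ is smooth with $d^m(f_*)=(d^mf)_*$ (see, e.g., \cite{Book}). The image
of a given continuous curve in $U\times E^m$ is covered by finitely many open
sets on which $d^mf$ satisfies a tame estimate. This gives one tame estimate
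for all curves in their union. The case $k=1$ follows from
$(f\circ\eta)'=df(\eta)\eta'$.\Punkt

\noindent{\bf Proof of Lemma~\ref{propag}.}
If $|t-s|\,\|\gamma\|_r<\ve$, apply ($*$) to the path
$t'\mto(t-s)\gamma(s+t'(t-s))$. This gives existence, uniqueness and the
estimate in~(a) between $s$ and~$t$, in either direction. For general
$\gamma$, divide the interval into $k>\|\gamma\|_r/\ve$ equal parts. We obtain
unique solutions on~$I$, and induction over the parts gives
\begin{equation}\label{glob}
\|R_\gamma(t,s)v\|_n\leq C\big(\|v\|_{n+kr}+\|\gamma\|_{n+kr}\|v\|_{kr}\big),
\end{equation}
where $C$ depends on $n$, $k$ and a bound for $\|\gamma\|_{kr}$. By
uniqueness, the $R_\gamma(t,s)$ are linear and
$R_\gamma(t,s)R_\gamma(s,s')=R_\gamma(t,s')$. They are automorphisms, since
the bracket of two solutions is a solution. This proves~(a).

By (\ref{glob}), these operators are equicontinuous for $\gamma$ in a bounded
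set. The identity
\[
R_\gamma(s')^{-1}-R_\gamma(s)^{-1}=
R_\gamma(s')^{-1}\big(R_\gamma(s)-R_\gamma(s')\big)R_\gamma(s)^{-1}
\]
then shows that $R_\gamma(s)^{-1}v$ is continuous in~$s$, and next that its
derivative is $-R_\gamma(s)^{-1}[v,\gamma(s)]$. Thus
$(R_\gamma^{-1}w)'=R_\gamma^{-1}(w'-[w,\gamma])$ for $w\in C^1(I,\cg)$, which
proves the first claim in~(c). It also yields
\begin{equation}\label{duh}
R_\chi(t,s)v-R_\gamma(t,s)v=
\int_s^tR_\gamma(t,t')\,[R_\chi(t',s)v,\chi(t')-\gamma(t')]\,dt'.
\end{equation}
By (\ref{glob}) and (\ref{duh}), the two maps in (b) are continuous and tame.
Take $\chi=\gamma+h\xi$ in (\ref{duh}), divide by $h$ and let $h\to0$. The
convergence is uniform for $s,t\in I$ and $v$ in a bounded set. As
$R_\gamma(t,t')$ is an automorphism, we obtain (\ref{dR}) and
\[
\partial_h|_{h=0}\,R_{\gamma+h\xi}^{-1}\zeta=-R_\gamma^{-1}[\zeta,\Theta_\gamma\xi].
\]
Both maps in (b) are linear in~$\zeta$. Their derivatives are therefore built
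from the maps themselves, $J$ and the bracket, by composition and addition.
By induction, derivatives of all orders exist and are tame.\Punkt

\noindent{\bf Proof of Lemma~\ref{evo}.}
Identify $G$ with a small open $0$-neighbourhood $\Omega\sub\cg$. The left
Maurer--Cartan form $\theta_x\colon\cg\to\cg$, the maps $\Ad(x)$ and their
inverses are smooth tame families for $x\in\Omega$, being built from
derivatives of the group operations. By Lemma~\ref{push}, the map
\[
D\colon\{\eta\in C^1_0(I,\cg)\colon\eta(I)\sub\Omega\}\to C(I,\cg),\qquad
D(\eta):=\theta_\eta\eta'
\]
is smooth tame. With $w:=\theta_\eta\zeta$, the Maurer--Cartan equation gives
\[
dD(\eta)\zeta=w'+[D(\eta),w]=\Ad(\eta)^{-1}(\Ad(\eta)w)'.
\]
So $dD(\eta)$ has the smooth tame inverse
$\xi\mto\theta_\eta^{-1}\Ad(\eta)^{-1}J\Ad(\eta)\xi$. By (T3), $D$ has a
smooth tame inverse $\Evol$ near~$0$.

For $\eta=\Evol(\gamma)$, a $C^1$-curve $u$ solves $u'=[u,\gamma]$ if and only
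if $\Ad(\eta)u$ is constant. Hence $u=\Ad(\eta)^{-1}v$ is the unique solution
with $u(0)=v$. It is tame in $(\gamma,v)$ and linear in~$v$, so (T1)
gives~($*$). The formulas (\ref{devol}) can now be read off.

If $G$ is a tame Lie group and $\gamma\in C(I,\cg)$, then the paths
$\gamma_k(t):=\frac1m\gamma(\frac{k+t}m)$ with $0\leq k<m$ lie in the domain of
$\Evol$ for large~$m$. The same $m$ works for all paths near~$\gamma$. Hence
$\evol(\gamma)=\evol(\gamma_0)\cdots\evol(\gamma_{m-1})$ exists and depends
smoothly on~$\gamma$.\Punkt

\noindent{\bf Proof of Lemma~\ref{stable}.}
Choose continuous functions $\phi_m\colon I\to[0,1]$ which vanish at the
points $k/m$, with $\int_0^1\phi_m\to1$. Put
$\chi_m(t):=\phi_m(t)\gamma(k/m)$ on $[\frac km,\frac{k+1}m]$. Each
$R_{\chi_m}(t,s)$ is a product of operators $\Ad(\exp y)$ with $y\in\ch$, and
so preserves~$\ch$. The sequence $(\chi_m)$ is bounded, and
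$\int_0^1\|\chi_m(t)-\gamma(t)\|_n\,dt\to0$ for all~$n$. By (\ref{glob}) and
(\ref{duh}), $R_{\chi_m}(t,s)v\to R_\gamma(t,s)v$. As $\ch$ is closed,
$R_\gamma(t,s)\ch\sub\ch$. Exchanging $s$ and $t$ gives equality.\Punkt

\noindent{\bf Proof of Lemma~\ref{isol}.}
Part (a) is the case $Z=\R$, $B=\{1\}$ of~(b). The map
$(x,v,y)\mto d^2f_v(x)(y,y)$ is continuous at~$0$, linear in~$v$ and quadratic
in~$y$. Hence there are $s$ and $C$ with $p(d^2f_v(x)(y,y))\leq C\|y\|_s^2$
for all~$y$, all $v\in B$ and all $x$ in a convex $0$-neighbourhood. If such
an $x$ is a common zero, Taylor's formula yields
\[
\nu(x)\leq C\|x\|_s^2\leq C'\nu(x)\|x\|_k.
\]
If also $C'\|x\|_k<1$, then $\nu(x)=0$ and hence $x=0$.\Punkt

{\small
\begin{thebibliography}{99}\itemsep0pt
\bibitem{Ali} S. Alinhac, \emph{Paracomposition et op\'erateurs
paradiff\'erentiels}, Comm. Partial Differential Equations {\bf 11} (1986), 87--121.
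\bibitem{Bir} G. Birkhoff, \emph{Analytical groups}, Trans. Amer. Math. Soc.
{\bf 43} (1938), 61--101.
\bibitem{Bon} J.-M. Bony, \emph{Calcul symbolique et propagation des
singularit\'es pour les \'equations aux d\'eriv\'ees partielles non
lin\'eaires}, Ann. Sci. \'Ecole Norm. Sup. {\bf 14} (1981), 209--246.
\bibitem{CF} M. Crainic and R.\,L. Fernandes, \emph{Integrability of Lie
brackets}, Ann. of Math. {\bf 157} (2003), 575--620.
\bibitem{DH} T. Diez and J. Huebschmann, \emph{Yang--Mills moduli spaces over
an orientable closed surface via Fr\'echet reduction}, arXiv:1704.01982.
\bibitem{DR} T. Diez and G. Rudolph, \emph{Slice theorem and orbit type
stratification in infinite dimensions}, arXiv:1812.04698.
\bibitem{DK} J.\,J. Duistermaat and J.\,A.\,C. Kolk, ``Lie Groups,'' Springer, 2000.
\bibitem{Eft} K. Eftekharinasab, \emph{A Frobenius theorem on Fr\'echet
manifolds}, arXiv:2604.22472.
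\bibitem{EK} W.\,T. van Est and Th.\,J. Korthagen, \emph{Non-enlargible Lie
algebras}, Indag. Math. {\bf 26} (1964), 15--31.
\bibitem{GN} H. Gl\"ockner and K.-H. Neeb, \emph{When unit groups of continuous
inverse algebras are regular Lie groups}, Studia Math. {\bf 211} (2012), 95--109.
\bibitem{Book} H. Gl\"ockner and K.-H. Neeb, ``Infinite-Dimensional Lie
Groups,'' arXiv:2602.12362.
\bibitem{Ham} R.\,S. Hamilton, \emph{The inverse function theorem of Nash and
Moser}, Bull. Amer. Math. Soc. {\bf 7} (1982), 65--222.
\bibitem{HS} Z. Han and F. Saluta, \emph{Completeness of the model space does
not force regularity for infinite-dimensional Lie groups}, arXiv:2607.28557.
\bibitem{KS} A. Kapustin and N. Sopenko, \emph{Local Noether theorem for
quantum lattice systems and topological invariants of gapped states},
J. Math. Phys. {\bf 63} (2022), 091903; arXiv:2201.01327.
\bibitem{Le1} J. Leslie, \emph{Some integrable subalgebras of the Lie algebras
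of infinite-dimensional Lie groups}, Trans. Amer. Math. Soc. {\bf 333} (1992), 423--443.
\bibitem{Le2} J. Leslie, \emph{On a diffeological group realization of certain
generalized symmetrizable Kac--Moody Lie algebras}, J. Lie Theory {\bf 13}
(2003), 427--442.
\bibitem{LR} E.\,H. Lieb and D.\,W. Robinson, \emph{The finite group velocity
of quantum spin systems}, Comm. Math. Phys. {\bf 28} (1972), 251--257.
\bibitem{Mil} J. Milnor, \emph{Remarks on infinite-dimensional Lie groups},
pp.\,1007--1057 in: ``Relativit\'e, groupes et topologie II,'' North-Holland, 1984.
\bibitem{Nee} K.-H. Neeb, \emph{Towards a Lie theory of locally convex groups},
Jpn. J. Math. {\bf 1} (2006), 291--468.
\bibitem{Omo} H. Omori, ``Infinite-Dimensional Lie Groups,'' Amer. Math. Soc., 1997.
\bibitem{Ro1} T. Robart, \emph{Sur l'int\'egrabilit\'e des sous-alg\`ebres de
Lie en dimension infinie}, Canad. J. Math. {\bf 49} (1997), 820--839.
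\bibitem{Ro2} T. Robart, \emph{On Milnor's regularity and the path-functor for
the class of infinite dimensional Lie algebras of CBH type}, Algebras Groups
Geom. {\bf 21} (2004), 367--386.
\bibitem{Swi} S. \'Swierczkowski, \emph{The path-functor on Banach Lie
algebras}, Indag. Math. {\bf 33} (1971), 235--239.
\bibitem{Vog} D. Vogt, \emph{Charakterisierung der Unterr\"aume von $s$},
Math. Z. {\bf 155} (1977), 109--117.
\end{thebibliography}}
\end{document}
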